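\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\sign{\operatorname{sign}}
\newcommand\eps{\varepsilon}
\newtheorem{theoremi}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example*}{Example}

\begin{document}
\title{Complete intersection surface singularities with a prescribed link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take any negative definite intersection matrix supported on a tree, and multiply it by a sufficiently divisible integer. We prove that, for all large genera of the exceptional curves, the resulting graph belongs to a hypersurface singularity if and only if it is numerically Gorenstein.

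We also determine, to any prescribed accuracy, the geometric genera that such a link carries. For complete intersections in $\C^{c+2}$ the ratio $p_g/(-K^2)$ fills out the interval $[\frac18+\frac1{24c},\frac14]$. For arbitrary normal singularities it fills out $[\frac18,\frac14]$.

Every homology sphere singularity link with infinite fundamental group has finite covers of this kind. On a single such cover, the signatures of the Milnor fibers of complete intersections can differ by an arbitrarily large factor.
\end{abstract}
\maketitle

Two questions about the link $\Sigma$ of a normal surface singularity run through the work of Neumann and Wahl \cite{NW90,NWa,NWb}. Is $\Sigma$ the link of a complete intersection? If it is, how much of the Milnor fiber does $\Sigma$ determine? For homology spheres they answer the first question positively under their semigroup condition. On the second they formulated the Casson Invariant Conjecture, which would make the signature, the Milnor number $\mu$ and the geometric genus $p_g$ functions of $\Sigma$.

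For a general link, a complete intersection can exist only if the canonical cycle $K$ of the resolution graph is integral. Such graphs are called \emph{numerically Gorenstein}. The general existence theorem is due to Popescu-Pampu.

\begin{theorem*}[\cite{PP}]
Every numerically Gorenstein graph is the resolution graph of a Gorenstein singularity.
\end{theorem*}

It gives no control over the equations. As for the second question, examples show that $p_g$ need not be topological when $b_1(\Sigma)>0$. For instance, $x^2+y^3+z^{18}=0$ and $z^2=y(x^4+y^6)$ share a link, and have $p_g=3$ and $p_g=2$ (see \cite{NS}).

We answer both questions for a class of links which meets the commensurability class of every homology sphere singularity link with infinite fundamental group. A \emph{tree matrix} is a negative definite symmetric integer matrix $A=(A_{vw})_{v,w\in V}$, nonnegative off the diagonal, such that the pairs with $A_{vw}>0$ are the edges of a tree. For $g=(g_v)$, let $\Gamma(A,g)$ be the resolution graph with intersection matrix $A$ and exceptional curves $E_v$ of genus $g_v$. Thus distinct curves $E_v$ and $E_w$ meet transversally in $A_{vw}$ points.

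\begin{theoremi}\label{thi:exist}
For each tree matrix $A$ there is a positive integer $k_0$ with the following property. Let $k$ be a positive multiple of $k_0$, and let all $g_v$ exceed a bound depending only on $A$ and $k$. Then $\Gamma(kA,g)$ is the resolution graph of an isolated hypersurface singularity in $\C^3$ if and only if it is numerically Gorenstein.
\end{theoremi}

Nothing is assumed about the discriminant form of $A$ or about the relative sizes of the genera.

Write $\kappa=-K^2$. For a graph $\Gamma$, let $R(\Gamma)$ be the set of ratios $p_g/\kappa$ of all normal singularities with graph $\Gamma$. Let $R_c(\Gamma)$ be the subset coming from complete intersections in $\C^{c+2}$. Put
$$I_c=\Bigl[\frac18+\frac1{24c},\ \frac14\Bigr],\qquad I_\infty=\Bigl[\frac18,\ \frac14\Bigr].$$
Call $\Gamma$ \emph{$\eps$--full} if $R_c(\Gamma)$ is within Hausdorff distance $\eps$ of $I_c$ for every $c\ge1$, and $R(\Gamma)$ is within Hausdorff distance $\eps$ of $I_\infty$.

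\begin{theoremi}\label{thi:range}
Given $\eps>0$, one can choose $k_0$ and the bound on the genera in Theorem \ref{thi:exist} so that all the numerically Gorenstein graphs $\Gamma(kA,g)$ there are $\eps$--full.
\end{theoremi}

So on these links, being a complete intersection places no restriction on $p_g$ to leading order. For large genera, the formulas of Laufer and Durfee convert the intervals as follows, where $F$ is the Milnor fiber.
$$\renewcommand\arraystretch{1.4}
\begin{array}{l|ccc}
 & p_g/\kappa & \mu/\kappa & -\sign(F)/\kappa\\ \hline
\text{hypersurfaces} & [\frac16,\frac14] & [1,2] & [\frac13,1]\\
\text{complete intersections in }\C^{c+2} & I_c & [\frac12+\frac1{2c},2] & [\frac1{3c},1]
\end{array}$$

\begin{theoremi}\label{thi:cover}
Let $\Sigma$ be a singularity link whose minimal good resolution graph is a tree with at least one node, and whose Seifert pieces all have hyperbolic base orbifolds. For example, $\Sigma$ may be any homology sphere link other than $S^3$ and $\Sigma(2,3,5)$. Then for every $\eps>0$ some finite cover of $\Sigma$ has an $\eps$--full graph.
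\end{theoremi}

The semigroup condition plays no role here. By the table, $\Sigma$ has covers which bound arbitrarily many non-homeomorphic Milnor fibers of hypersurfaces. It also has covers which bound Milnor fibers of complete intersections with an arbitrarily large ratio of signatures. Hence any formula for the signature in terms of the link must fail badly after passing to finite covers.

The failure begins as soon as the first Betti number is positive.

\begin{example*}
The hypersurfaces
$$y^2-x^5(x-z^2)^2+z^{15}=0,\qquad (x^2-yz^2)^2-4xy^2z-y^3+z^{13}=0$$
have the same link, with $H_1=\Z$. Their Milnor numbers are $83$ and $71$.
\end{example*}

These results fall short of a complete solution of the realization problem. Our method needs the factor $k$, and it allows no cycles in the graph except those formed by multiple edges. All links that we construct have $b_1>0$. We therefore do not decide the Casson Invariant Conjecture itself, nor the question from \cite{MN} of whether a rational homology sphere link determines the geometric genus of a hypersurface.

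The constants $\frac18+\frac1{24c}$ go back to Kerner and N\'emethi \cite{KN}. They found them, in an equivalent form, as limits for cones over complete intersection curves, where the link varies with the degrees. Enokizono \cite{En} proved that they are lower bounds, and we use his theorem for the left ends of the $I_c$. The ratio $\frac14$ corresponds to Tomari's bound $8p_g<\mu$ for double points \cite{To}. The new point is that all intermediate values are approached on one link, whose matrix is prescribed up to scale. For rational homology sphere links and arbitrary analytic structures, the set of values of $p_g$ is studied by Nagy \cite{Na}.

The construction combines two familiar devices. The first is a Kummer cover, as in \cite{Hi}, with redundant branch curves that keep the cover smooth, as in \cite{Ka}. The second lowers the embedding dimension by adding to an equation a variable of higher order. This is how a plane branch arises from its monomial curve \cite{Te}, and how the hypersurface examples of \cite{NWb} arise.

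Section \ref{sec:bounds} collects the bounds on $p_g$. Section \ref{sec:plane} realizes a rescaling of any tree matrix on a modification of $\C^2$. In Section \ref{sec:eq} we write down the equations and resolve them, and in Section \ref{sec:milnor} we compute their Milnor numbers. Section \ref{sec:proof} proves Theorems \ref{thi:exist} and \ref{thi:range}. Section \ref{sec:covers}, which is purely topological, deduces Theorem \ref{thi:cover}. The example is checked in the Appendix (Section \ref{sec:app}).

\section{Bounds for the geometric genus}\label{sec:bounds}

If all $g_v\ge1$, then $\Gamma(A,g)$ is the graph of a minimal resolution. By \cite{Ne81} it carries the same information as the oriented link. The cycle $K$ is defined by $K\cdot E_v=2g_v-2-A_{vv}$, and we put $E=\sum E_v$. For a complete intersection with this graph, the formulas of Laufer and Durfee \cite{La77,Du,Wa} read
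\begin{equation}\label{eq:laufer}
1+\mu=12p_g-\kappa+\chi(E),\qquad \sign(F)=\kappa-8p_g-|V|.
\end{equation}
For fixed $A$, the coefficients of $K$, the genera $g_v$ and $\chi(E)$ are all $O(\sqrt\kappa)$. This gives the table in the introduction.

\begin{theorem}[Enokizono \cite{En}]\label{th:en}
An isolated complete intersection surface singularity of embedding dimension $n\ge3$ satisfies $-K^2\le \frac{24(n-2)}{3n-5}\,p_g$, where $K$ is the canonical cycle of the minimal resolution.
\end{theorem}

The coefficient increases with $n$. Thus $p_g/\kappa\ge\frac18+\frac1{24c}$ for complete intersections in $\C^{c+2}$.

For arbitrary singularities we use the arithmetic genus \cite{Wg} and a computation sequence close to a straight line (compare \cite{NS}).

\begin{proposition}\label{prop:bounds}
Fix $A$. Every normal singularity with numerically Gorenstein graph $\Gamma(A,g)$, where all $g_v\ge1$, satisfies
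$$\kappa/8-O(\sqrt\kappa)\le p_g\le\kappa/4+O(\sqrt\kappa),$$
with constants depending only on $A$.
\end{proposition}

\begin{proof}
Put $Z=-K=\sum z_vE_v$. Since $K\cdot E_v>0$ for all $v$, the $z_v$ are positive integers. For $W=\lfloor Z/2\rfloor$, Riemann--Roch gives
$$p_g\ge h^1(\mathcal O_W)\ge \tfrac12W\cdot(W+K)=\kappa/8+O(\sqrt\kappa).$$

On a resolution, $H^1(L)=0$ for every line bundle with $L\cdot E_v\ge K\cdot E_v$ for all $v$ \cite{La72}. Taking $L=\mathcal O(-Z)$ gives $p_g=h^1(\mathcal O_Z)$.

Order the pairs $(v,i)$ with $0\le i<z_v$ by increasing $\tau=i/z_v$. Build up $Z$ from $0$ by adding one copy of $E_v$ for each pair, in this order. Let $Z'$ be the cycle reached just before the step $(v,i)$. The sequence
$$0\to\mathcal O_{E_v}(-Z')\to\mathcal O_{Z'+E_v}\to\mathcal O_{Z'}\to0$$
shows that this step raises $h^1$ by at most $h^1(\mathcal O_{E_v}(-Z'))$.

The coefficients of $Z'-\tau Z$ lie in $[0,1]$, so $\mathcal O_{E_v}(-Z')$ has degree $d=\tau K\cdot E_v+O(1)$. If $0\le d\le 2g_v-2$, its $h^1$ is at most $g_v-d/2$ by Clifford's theorem and Riemann--Roch. If $d>2g_v-2$, its $h^1$ vanishes. If $d<0$, then $d=O(1)$ and $h^1=g_v-1-d$. In each case $h^1\le\frac12(1-\tau)K\cdot E_v+O(1)$. Summing over all pairs,
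\[p_g\le\sum_v\Bigl(\frac{z_v+1}4\,K\cdot E_v+O(z_v)\Bigr)=\kappa/4+O(\sqrt\kappa).\qedhere\]
\end{proof}

\section{Tree matrices and modifications of the plane}\label{sec:plane}

Fix a tree matrix $A$ and a vertex $o\in V$. The entries of $-A^{-1}$ are positive. So there is a vector $t$ of positive integers with $(At)_v=0$ for $v\ne o$ and $(At)_o<0$.

Enlarge the tree to a tree $T$ by attaching a new vertex $*$ to $o$. We set $t_*=1$, and we extend every other vector $\xi\in\R^V$ by $\xi_*=0$. Give the edges of $T$ the positive integer weights
$$c_{vw}=t_vt_wA_{vw}\quad(v,w\in V),\qquad c_{o*}=-t_o(At)_o.$$
Let $D$ be a common multiple of the weights, and put $\ell_{vw}=D/c_{vw}$. Expanding squares gives
\begin{equation}\label{eq:form}
|\xi|^2:=\sum_{\text{edges }vw\text{ of }T}\frac{(\xi_v-\xi_w)^2}{\ell_{vw}}
=-\frac1D\sum_{v,w\in V}t_vt_wA_{vw}\xi_v\xi_w .
\end{equation}
We write $\langle\ ,\ \rangle$ for the associated inner product and $e_v$ for the standard basis of $\R^V$. We shall use the lattices $M\subset\Z^V\subset M'$ given by
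\begin{align*}
M&=\{m\in\Z^V: m_v\equiv m_w \bmod \ell_{vw}\text{ for each edge $vw$ of $T$}\},\\
M'&=\{\xi\in\R^V: t_v\xi_v\in\Z\text{ for all }v\}.
\end{align*}

\begin{lemma}\label{le:base}
There is a normal modification $Y\to(\C^2,0)$ with smooth exceptional curves $C_v$ $(v\in V)$ which has the following properties. Here $C_*$ denotes the strict transform of the line $x=0$.
\begin{enumerate}
\item Distinct curves $C_v$ and $C_w$ meet exactly when $vw$ is an edge of $T$, and then in one point. There $Y$ is the quotient of $\C^2$ by $(a,b)\mapsto(ha,h^{-1}b)$, $h^{\ell_{vw}}=1$, and the two curves are the images of $a=0$ and $b=0$. Elsewhere $Y$ is smooth.
\item $(\sum_{v\in V}\xi_vC_v)^2=-|\xi|^2$.
\item Let $m\in M$ have $\langle m,e_v\rangle>0$ for all $v$. Then there is a reduced $\varphi\in\C\{x,y\}$ with divisor $\sum m_vC_v+B$ on $Y$, where $B$ consists of $\langle m,e_v\rangle$ disjoint discs transverse to $C_v$ for each $v\in V$. The discs may be placed at any distinct points other than those in {\rm(1)}.
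\end{enumerate}
\end{lemma}

\begin{proof}
Subdivide each edge $vw$ of $T$ into $\ell_{vw}$ edges. Let $*$ stand for the line $x=0$, and blow up the origin to create its neighbor. Create each further vertex by blowing up a general point on the curve of its predecessor. Each compact curve then has self-intersection equal to minus its valency. So minus the square of a compact cycle is the sum, over the small edges, of the squared differences of its coefficients.

The subdividing vertices form strings of $(-2)$--curves. Contracting them gives $Y$ and (1). The pull-back of $\sum\xi_vC_v$ is obtained by linear interpolation along the strings, and this gives (2).

In (3), the numbers $\langle m,e_v\rangle=\sum_w(m_v-m_w)/\ell_{vw}$ are integers. Choose the discs, and let $\varphi$ be a reduced equation of their image in $\C^2$. The divisor of $\varphi$ has intersection number zero with each $C_v$. By (2), its exceptional part is $\sum m_vC_v$.
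\end{proof}

Put $C=\sum_{v\in V}C_v$. Representing $K_Y$ by the divisor of $dx\wedge dy$, we have
$$K_Y+C=\sum\alpha_vC_v\qquad\text{with }\alpha\in\Z^V.$$

\section{Equations associated to a tree matrix}\label{sec:eq}

\begin{definition}
A \emph{radical system with $c$ chains} consists of a finite set $J$, partitioned into $c$ linearly ordered chains, together with an integer $n_i\ge2$ and a vector $\delta_i\in M'$ with $n_i\delta_i\in M$ for each $i\in J$. We write $i^+$ for the successor of $i$ in its chain, if there is one, and we require:
\begin{itemize}
\item[(R1)] $\langle\delta_i,e_v\rangle>0$ for all $i\in J$ and $v\in V$;
\item[(R2)] for each $v\in V$, at least two indices $i$ satisfy $\delta_i\equiv e_v/t_v\bmod M$;
\item[(R3)] $\delta_{i^+,v}>n_i\delta_{i,v}$ for all $v\in V$, whenever $i^+$ exists.
\end{itemize}
We put $N=\prod n_i$, $\gamma_i=(n_i-1)\delta_i$ and $\gamma=\sum\gamma_i$.
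\end{definition}

Apply Lemma \ref{le:base} to the vectors $n_i\delta_i$. We get functions $\varphi_i$, whose strict transforms $B_i$ we take to be pairwise disjoint. For $s\in\C$ let $X_s\subset\C^2\times\C^J$ be the germ at the origin given by
\begin{equation}\label{eq:main}
z_i^{n_i}=\varphi_i(x,y)+s\,z_{i^+},\qquad i\in J,
\end{equation}
where the last term is omitted if $i$ ends its chain.

For $s\ne0$ all the variables $z_{i^+}$ can be eliminated. This leaves $c$ equations in $\C^{c+2}$. After constants are absorbed into the $\varphi_i$, a chain $1,\dots,r$ contributes the equation
$$\bigl(\cdots\bigl((z_1^{n_1}-\varphi_1)^{n_2}-\varphi_2\bigr)^{n_3}\cdots\bigr)^{n_r}=\varphi_r .$$

\begin{theorem}\label{th:res}
For all small $s$, the germ $X_s$ is an isolated complete intersection surface singularity. It has a good resolution with exceptional curves $E_v$ $(v\in V)$, intersection matrix $(N/D)A$, and
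\begin{equation}\label{eq:can}
K+E\equiv\sum_v t_v(\alpha_v-\gamma_v)E_v .
\end{equation}
Its Milnor number does not depend on $s$.
\end{theorem}

In \eqref{eq:can}, $\gamma_v$ is the $v$--th coordinate of $\gamma$.

\begin{proof}
Let $s$ range over a small disc $\Delta$, and let $\mathcal X$ be the total space of \eqref{eq:main}. Working backwards along each chain, one sees that $\mathcal X$ is finite over a neighborhood of $\{0\}\times\Delta$ in $\C^2\times\Delta$, and that $z=0$ over $x=y=0$.

\smallskip\noindent\emph{Step 1: local charts.}
Near a point $p\in C$ we write $Y=U/H$, where $U$ is a bidisc with coordinates $u,u'$ and $H$ is a finite diagonal group. There are two cases.

(a) Suppose $p=C_v\cap C_w$, where $v\in V$ and possibly $w=*$. With $a,b$ as in Lemma \ref{le:base}, put $a=u^{t_v}$ and $b=(u')^{t_w}$. Then
$$H=\{(h,h'): h^{t_v}(h')^{t_w}=1,\ h^{t_v\ell_{vw}}=1\}.$$
Put $\omega_i=u^{t_v\delta_{i,v}}(u')^{t_w\delta_{i,w}}$.

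(b) Suppose $p$ is any other point of $C_v$. Take coordinates $a,u'$ with $C_v=\{a=0\}$, and with $B_j=\{u'=0\}$ if $p$ lies on some $B_j$. Put $a=u^{t_v}$, let $H$ be the group of $t_v$--th roots of unity acting on $u$, and put $\omega_i=u^{t_v\delta_{i,v}}$.

In both cases $\varphi_i=\omega_i^{n_i}\psi_i$, and $\psi_i$ is $H$--invariant because $n_i\delta_i\in M$. The $\psi_i$ are units, except that $\psi_j$ is $u'$ times a unit when $p\in B_j$. By (R3), $\eta_i=\omega_{i^+}/\omega_i^{n_i}$ is a holomorphic monomial vanishing at the origin of $U$. The substitution $z_i=\omega_i\zeta_i$ turns \eqref{eq:main} into
\begin{equation}\label{eq:chart}
\zeta_i^{n_i}=\psi_i+s\,\eta_i\zeta_{i^+}.
\end{equation}
These equations define a space $\mathcal W$ which is finite over $U\times\Delta$. The group $H$ acts on $\mathcal W$, multiplying $\zeta_i$ by the inverse of the character of $\omega_i$.

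Consider a point of $\mathcal W$ with $u=u'=s=0$. There $\zeta_i\ne0$, except for $i=j$ when $p\in B_j$. If $p$ lies on no $B_j$, the implicit function theorem solves \eqref{eq:chart} for all the $\zeta_i$, so $(u,u',s)$ are coordinates on $\mathcal W$. If $p\in B_j$, it solves \eqref{eq:chart} for $u'$ and the $\zeta_i$ with $i\ne j$, so $(u,\zeta_j,s)$ are coordinates.

The stabilizer in $H$ of this point is trivial. Indeed, by (R2) there is an index $i$ with $\zeta_i\ne0$ such that $\omega_i$ has the same character as $u$. So the stabilizer acts trivially on $u$, which settles case (b). In case (a) with $w\in V$, the same argument applies to $u'$. If $w=*$, then $h=1$ forces $h'=1$, since $t_*=1$. After shrinking $U$ and $\Delta$, therefore, $\mathcal W/H$ is smooth over $\Delta$, with the local coordinates just described.

\smallskip\noindent\emph{Step 2: simultaneous resolution.}
Away from $C$ the $\omega_i$ are units, so there $\mathcal W/H$ agrees with $\mathcal X$. The spaces $\mathcal W/H$ are normal and finite over open subsets of $Y\times\Delta$. They therefore glue to the normalization $\widetilde{\mathcal X}$ of the strict transform of $\mathcal X$ over $Y\times\Delta$. Finitely many charts cover $C$. So over a small ball $\mathbb B\subset\C^2$ and a small $\Delta$, the map $\widetilde{\mathcal X}\to\Delta$ is smooth, and its exceptional divisor has relative normal crossings.

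It follows that $X_s\setminus0$ is a smooth surface. Hence $X_s$ is an isolated complete intersection, and in particular normal. It is resolved by the fiber $\widetilde X_s$ of $\widetilde{\mathcal X}$.

By Ehresmann's theorem, the parts of the $\widetilde X_s$ over $\mathbb B$ are diffeomorphic for small $s$, compatibly with their exceptional curves. So the resolution graph is constant. Moreover, the part of $X_s$ over $\mathbb B$ has Euler characteristic $1$, as it does for $s=0$, and $0$ is its only singular point. A small smoothing of it thus has Euler characteristic $1+\mu(X_s)$. This smoothing is also a Milnor fiber of $X_0$, so $\mu(X_s)=\mu(X_0)$.

\smallskip\noindent\emph{Step 3: the graph.}
We may now take $s=0$. Let $G=\prod\Z/n_i$ act by multiplying the $z_i$ by roots of unity. The map $\pi\colon\widetilde X_0\to Y$ is the quotient by $G$ and has degree $N$. By the charts, it has ramification index $t_v$ along $C_v$ and $n_j$ along $B_j$, and it is ramified along no other curve.

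The reduced preimage $E_v$ of $C_v$ is smooth, and the abelian group $G$ permutes its components transitively. By (R1), every $B_j$ meets $C_v$. The $j$--th factor of $G$ fixes the points over $B_j\cap C_v$. It therefore preserves one component of $E_v$, and hence all of them. These factors generate $G$, so $E_v$ is connected.

Since $\pi^*C_v=t_vE_v$, Lemma \ref{le:base} and \eqref{eq:form} give
$$E_v\cdot E_w=\frac{N\,C_v\cdot C_w}{t_vt_w}=\frac ND A_{vw}.$$
The Hurwitz formula gives $K+E=\pi^*\bigl(K_Y+C+\sum_j(1-1/n_j)B_j\bigr)$. Substituting $B_j\equiv-n_j\sum_v\delta_{j,v}C_v$ yields \eqref{eq:can}.
\end{proof}

\section{Milnor fibers}\label{sec:milnor}

By Theorem \ref{th:res}, the link depends only on $N$ and the sum $\gamma$. The geometric genus also depends on how $\gamma$ is split into the $\gamma_i$.

\begin{proposition}\label{prop:pg}
Fix the data of Section \ref{sec:plane} and the $n_i$, and put $L=1+\sum|\gamma_i|$. As the $\delta_i$ vary, the singularities $X_s$ satisfy
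$$\kappa=N|\gamma|^2+O(L),\qquad
p_g=N\Bigl(\frac{|\gamma|^2}8+\frac1{24}\sum_i\frac{n_i+1}{n_i-1}|\gamma_i|^2\Bigr)+O(L).$$
\end{proposition}

\begin{proof}
The formula for $\kappa$ follows from \eqref{eq:can} and \eqref{eq:form}. Also $\chi(E)=O(L)$ by \eqref{eq:can} and adjunction.

To find $\mu$ we take $s=0$. The Milnor fiber is the surface $z_i^{n_i}=\varphi_i-\eps_i$ over $\mathbb B$, for small generic $\eps_i$. It is a cover of $\mathbb B$ of degree $N$, branched with index $n_i$ along the Milnor fiber $F_i=\{\varphi_i=\eps_i\}$ of $\varphi_i$. The $F_i$ meet transversally, and no three meet. Counting preimages gives
$$\frac{1+\mu}N=1-\sum_i\Bigl(1-\frac1{n_i}\Bigr)\chi(F_i)
+\sum_{i<j}\Bigl(1-\frac1{n_i}\Bigr)\Bigl(1-\frac1{n_j}\Bigr)\#(F_i\cap F_j),$$
where the last sum is over unordered pairs.

Put $m_i=n_i\delta_i$. The function $\varphi_i$ has order $m_{i,v}$ on each of the $\langle m_j,e_v\rangle$ discs of $B_j$ at $C_v$. Hence $\#(F_i\cap F_j)=\langle m_i,m_j\rangle$.

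By A'Campo's formula \cite{AC}, $\chi(F_i)$ is a sum over the exceptional curves of an embedded resolution of $\varphi_i$. Each curve contributes the order of $\varphi_i$ along it, times its Euler characteristic after removing the other components of the divisor of $\varphi_i$. Use the smooth surface from the proof of Lemma \ref{le:base}. Removing the points of $B_i$ contributes $-\sum_vm_{i,v}\langle m_i,e_v\rangle=-|m_i|^2$. The rest is a fixed linear function of $m_i$. Therefore
\begin{align*}
\frac\mu N&=\sum_i\frac{n_i}{n_i-1}|\gamma_i|^2+\sum_{i<j}\langle\gamma_i,\gamma_j\rangle+O(L)\\
&=\frac12|\gamma|^2+\frac12\sum_i\frac{n_i+1}{n_i-1}|\gamma_i|^2+O(L).
\end{align*}
Now apply \eqref{eq:laufer}.
\end{proof}

\section{Prescribed genera and Theorems \ref{thi:exist} and \ref{thi:range}}\label{sec:proof}

Fix an integer $h\ge2$. Put $n=2D\prod_v t_v$, so that $nM'\subset D\Z^V\subset M$. Let
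$$k_0=2^{h^2}n^{2|V|+1}/D,$$
which is an even integer, and let $k=k'k_0$ be a positive multiple of it. We take $J$ to consist of the following indices, with the indicated exponents $n_i$ and classes of $\delta_i$ in $M'/M$:
\begin{itemize}
\item for each $v\in V$, two indices with exponent $n$ and class $e_v/t_v$;
\item one index $i_0$ with exponent $n$, whose class will be chosen below;
\item if $k'>1$, one index with exponent $k'$ and class $0$;
\item $h^2$ indices with exponent $2$ and class $0$.
\end{itemize}
Then $N=kD$, and (R2) holds. Call the last $h^2$ indices the \emph{square roots}.

For $1\le c\le h$, arrange the square roots into $c$ chains, each of length at least $h$. Put all other indices at the beginning of the first chain. Let $\Lambda_c$ be the set of $\lambda\in\R^J$ with
$$\lambda_i>0,\qquad\sum\lambda_i=1,\qquad
\frac{\lambda_{i^+}}{n_{i^+}-1}>\frac{n_i\lambda_i}{n_i-1}\quad\text{whenever $i^+$ exists}.$$
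This set is nonempty and convex. Define
$$Q(\lambda)=\sum_i\frac{n_i+1}{n_i-1}\lambda_i^2 .$$

\begin{proposition}\label{prop:realize}
Fix $\lambda\in\Lambda_c$. If $\Gamma(kA,g)$ is numerically Gorenstein and $\min g_v$ is sufficiently large, then $\Gamma(kA,g)$ is the graph of an isolated complete intersection in $\C^{c+2}$ with
$$\frac{p_g}\kappa=\frac18+\frac{Q(\lambda)}{24}+o(1)\qquad\text{as }\min g_v\to\infty .$$
\end{proposition}

\begin{proof}
Write $-(K+E)=\sum p_vE_v$ on $\Gamma(kA,g)$. The $p_v$ are integers, so the vector $\beta$ with $\beta_v=\alpha_v+p_v/t_v$ lies in $M'$. Adjunction gives $-k(Ap)_v=2g_v+O(1)$. By \eqref{eq:form},
$$\langle\beta,e_v\rangle=\frac{2t_v}{kD}\,g_v+O(1).$$
Thus all $\langle\beta,e_v\rangle$ tend to infinity with $\min g_v$. So do all $\beta_v$, since $-A^{-1}$ has positive entries.

Single out one square root $i_1$. For $i\ne i_0,i_1$, choose $\delta_i$ in its prescribed class, at bounded distance from $\lambda_i\beta/(n_i-1)$. Multiplication by $n-1$ acts as $-1$ on $M'/M$. So there is a class for $\delta_{i_0}$ such that
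$$\delta_{i_1}:=\beta-\sum_{i\ne i_1}(n_i-1)\delta_i$$
lies in $M$. Choose $\delta_{i_0}$ in that class, at bounded distance from $\lambda_{i_0}\beta/(n-1)$. Since $n_{i_1}-1=1$, we then have
$$\gamma=\beta,\qquad\gamma_i=\lambda_i\beta+O(1)\quad\text{for all }i\in J.$$

For large $\min g_v$, condition (R1) holds because $\lambda_i>0$ and $\langle\beta,e_v\rangle\to\infty$. Condition (R3) holds because the inequalities defining $\Lambda_c$ are strict and $\beta_v\to\infty$. So we have a radical system with $c$ chains.

For small $s\ne0$, the singularity $X_s$ is a complete intersection in $\C^{c+2}$. By Theorem \ref{th:res} it has matrix $kA$ and $K+E\equiv-\sum p_vE_v$. These data determine the genera, so its graph is $\Gamma(kA,g)$. Proposition \ref{prop:pg} gives the value of $p_g/\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thi:exist}]
A hypersurface is Gorenstein, so the condition is necessary. For sufficiency take $h=2$, $c=1$ and any $\lambda\in\Lambda_1$ in Proposition \ref{prop:realize}.
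\end{proof}

\begin{lemma}\label{le:Q}
The set $Q(\Lambda_c)$ contains the open interval $(1/c+2/h,\,3)$.
\end{lemma}

\begin{proof}
The set $Q(\Lambda_c)$ is an interval. The closure of $\Lambda_c$ is defined by the corresponding weak inequalities, and we evaluate $Q$ at two of its points.

First put $\lambda_i=1$ for the last square root of one chain, and $\lambda_i=0$ otherwise. Then $Q=3$.

Next put $\lambda_i=0$ outside the square roots. In a chain with $r$ square roots, give them the successive values $2^j/(c(2^r-1))$ for $0\le j<r$. This chain contributes
$$\frac{4^r-1}{c^2(2^r-1)^2}=\frac1{c^2}\Bigl(1+\frac2{2^r-1}\Bigr)$$
to $Q$. As $2^r-1\ge r\ge h$, the total is at most $1/c+2/h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thi:range}]
Take $h\ge\max(2,1/\eps)$. By Lemma \ref{le:Q}, for each $c\le h$ there are finitely many $\lambda\in\Lambda_c$ such that every point of $I_c$ is within $\eps/4$ of one of the numbers $\frac18+\frac1{24}Q(\lambda)$.

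Let $\Gamma=\Gamma(kA,g)$ be numerically Gorenstein with $\min g_v$ large. Applying Proposition \ref{prop:realize} to these finitely many $\lambda$ shows that every point of $I_c$ is within $\eps/2$ of $R_c(\Gamma)$ for $c\le h$. For $c>h$ we have $R_h(\Gamma)\subset R_c(\Gamma)\subset R(\Gamma)$, and every point of $I_\infty$ is within $1/(24h)$ of $I_h$. So in all cases each point of the interval is within $\eps$ of the corresponding set.

Conversely, for large $\min g_v$, Theorem \ref{th:en} and Proposition \ref{prop:bounds} place each set within $\eps$ of its interval.
\end{proof}

\section{Finite covers and Theorem \ref{thi:cover}}\label{sec:covers}

We use the standard way of building covers of graph manifolds piece by piece (see \cite{LW,Ne97}).

Let $\Sigma$ be a singularity link. A \emph{node} of its minimal good resolution graph is a vertex of positive genus or of valency at least three. Assume that there is a node, and contract all strings. There remains one curve $S_v$ for each node $v$. Let $A^0$ be the rational intersection matrix of these curves.

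Each $S_v$ carries two kinds of marked points. A \emph{leg point} comes from a string which ends in a leaf. An \emph{edge point} comes from a string, possibly empty, which leads to a node. The \emph{order} of a marked point is the absolute determinant of its string, which is $1$ for an empty string. We assume that no string joins a node to itself. An edge point of order $\nu$ on $S_v\cap S_w$ contributes $1/\nu$ to $A^0_{vw}$.

The link is a union of Seifert pieces $\Sigma_v$. The base orbifold of $\Sigma_v$ is $S_v$, with discs around the edge points removed, and with cone points at the leg points. Let $\phi_v$ be the class of a general fiber. On the torus belonging to an edge point of order $\nu$, the class $\phi_w$ winds $\nu$ times around that point of $S_v$. Filling $\Sigma_v$ along all these classes gives a closed Seifert manifold with Euler number $A^0_{vv}$ (see \cite{Ne81,Ne97}).

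\begin{lemma}\label{le:cover}
Let $k$ and $f$ be positive integers with $kA^0$ integral. Suppose that each $S_v$ has a connected cover $\widetilde S_v$ of degree $kf$, unramified outside the marked points, whose ramification indices are all $\nu$ over a leg point of order $\nu$, and all $f\nu$ over an edge point of order $\nu$. Let $g_v$ be the genus of $\widetilde S_v$. Then $\Sigma$ has a finite cover with plumbing graph $\Gamma(kA^0,g)$.
\end{lemma}

\begin{proof}
Pulling back $\Sigma_v$ gives an unbranched cover, which is a circle bundle over $\widetilde S_v$ with discs removed. Each of its boundary tori corresponds to the lattice spanned by $\phi_v$ and $f\phi_w$. The curves $f\phi_w$ are sections over the boundary. The Euler number relative to them is $kfA^0_{vv}$, which is divisible by $f$.

So there is a further cover, of degree $f$ along the fibers, to which these sections lift. Its relative Euler number is $kA^0_{vv}$. Over an edge point of order $\nu$ it has $k/\nu$ boundary tori, each with lattice spanned by $f\phi_v$ and $f\phi_w$.

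This description is symmetric in $v$ and $w$, so the pieces glue to a cover of $\Sigma$. Each gluing exchanges the oriented fiber and the oriented section. The cover is therefore the plumbed manifold of $\Gamma(kA^0,g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thi:cover}]
Give $S_v$ a cone point of order $\nu$ at each leg point of order $\nu$, and one of order $f\nu$ at each edge point of order $\nu$. By hypothesis, these closed orbifolds are hyperbolic for large $f$. Each is then finitely covered by a surface of genus at least two. After further unramified covers we may assume that all the degrees equal $kf$, with $kA^0$ integral. By Lemma \ref{le:cover} we may thus replace $\Sigma$ by a link with graph $\Gamma(A,g^1)$, where $A$ is a tree matrix and all $g^1_v\ge2$.

There are now no leg points, and all edge points have order $1$. Let $k$ be the even integer $k_0$ supplied by Theorem \ref{thi:range} for $A$ and $\eps$. Take a connected unramified cover of $S_v$ of degree $k$. It has an even number of points over the edge points. Given any $f$, take a connected cyclic cover of it of degree $f$, with local monodromy $+1$ at half of these points and $-1$ at the other half. Lemma \ref{le:cover} gives a cover of $\Sigma$ with graph $\Gamma(kA,g)$.

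The number $-(K+E)\cdot E_v$ is the Euler characteristic of $E_v$ with its edge points removed. In the cover it has been multiplied by $kf$, while the matrix has been multiplied by $k$. So the coefficients of $K+E$ have been multiplied by $f$, and they are integers when $f$ is sufficiently divisible. Moreover, all $g_v$ tend to infinity with $f$. Theorem \ref{thi:range} now applies.

It remains to check the hypothesis for homology spheres. Their graphs are trees, and the orders of the leg points at a node are pairwise coprime \cite{EN}. Hence the only base orbifold which is not hyperbolic is that of $\Sigma(2,3,5)$. The only homology sphere link without a node is $S^3$.
\end{proof}

\section{Appendix: two hypersurfaces whose link has $H_1=\Z$}\label{sec:app}

The example in the introduction is a degeneration of the classical pair $y^2=x^7+z^{14}$ and $y^3=x^4+z^{12}$, which also share a link. Each of its two equations has the form
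$$z^d\bigl(q(x/z^a,y/z^b)+z\bigr)=0,\qquad d=ab,$$
where
\begin{align*}
(a,b)&=(2,7),& q(\xi,\eta)&=\eta^2-\xi^5(\xi-1)^2;\\
(a,b)&=(3,4),& q(\xi,\eta)&=(\xi^2-\eta)^2-4\xi\eta^2-\eta^3 .
\end{align*}

Blow up with weights $(a,b,1)$. The exceptional curve is the closure of $q=0$ in the weighted projective plane. It has arithmetic genus $3$, misses the singular points of that plane, and is smooth at its one point with $z=0$. In the chart of $z$ the blown-up surface is $q+z=0$. So the surface is smooth, and the curve has self-intersection $-d/ab=-1$.

The first curve has an $A_4$ point at the origin and a node at $(1,0)$. The second is parametrized by $(\tau^2+\tau^3,\tau^4)$. It has an $A_4$ point at $\tau=0$, and the values $\tau=-1\pm i$ both map to $(2,-4)$. As the arithmetic genus is $3$, this point is a node and there are no further singularities.

The two surfaces therefore have the same good resolution graph. It is unimodular, its curves are rational, and it has one cycle. Thus the common link has $H_1=\Z$.

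In both cases $q$ has $(a-1)(b-1)=6$ critical points, counted with multiplicity, and $5$ of them lie on $q=0$. The polar curve with respect to $z$ is the union of the $\C^*$--orbits through these points. Along such an orbit the equation has order $d+1$ if the point lies on $q=0$, and order $d$ otherwise. By the formula of L\^e and Teissier \cite{Te73}, the sum $6d+5$ of these orders equals $\mu$ plus the Milnor number $6$ of the section $z=0$. Hence $\mu=6d-1$, which is $83$ and $71$ respectively. By the formulas of Laufer and Durfee, the geometric genera differ by $1$ and the signatures by $8$.

\begin{thebibliography}{99}
\bibitem{AC} N. A'Campo, \emph{La fonction z\^eta d'une monodromie}, Comment. Math. Helv. 50 (1975).
\bibitem{Du} A. Durfee, \emph{The signature of smoothings of complex surface singularities}, Math. Ann. 232 (1978).
\bibitem{EN} D. Eisenbud, W. D. Neumann, \emph{Three-dimensional link theory and invariants of plane curve singularities}, Ann. of Math. Studies 110 (1985).
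\bibitem{En} M. Enokizono, \emph{Durfee-type inequality for complete intersection surface singularities}, Duke Math. J. 170 (2021); arXiv:1805.04999.
\bibitem{Hi} F. Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in: Arithmetic and Geometry II, Progr. Math. 36 (1983).
\bibitem{Ka} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).
\bibitem{KN} D. Kerner, A. N\'emethi, \emph{A counterexample to Durfee's conjecture}, arXiv:1109.4869.
\bibitem{La72} H. Laufer, \emph{On rational singularities}, Amer. J. Math. 94 (1972).
\bibitem{La77} H. Laufer, \emph{On $\mu$ for surface singularities}, Proc. Sympos. Pure Math. 30 (1977).
\bibitem{LW} J. Luecke, Y.-Q. Wu, \emph{Relative Euler number and finite covers of graph manifolds}, in: Geometric Topology (Athens, GA, 1993), Amer. Math. Soc. (1997).
\bibitem{MN} R. Mendris, A. N\'emethi, \emph{The link of $\{f(x,y)+z^n=0\}$ and Zariski's conjecture}, Compos. Math. 141 (2005).
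\bibitem{Na} J. Nagy, \emph{The possible values of geometric genera of normal surface singularities}, arXiv:1911.07300.
\bibitem{NS} A. N\'emethi, B. Sigurdsson, \emph{The geometric genus of hypersurface singularities}, J. Eur. Math. Soc. 18 (2016); arXiv:1310.1268.
\bibitem{Ne81} W. D. Neumann, \emph{A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves}, Trans. Amer. Math. Soc. 268 (1981).
\bibitem{Ne97} W. D. Neumann, \emph{Commensurability and virtual fibration for graph manifolds}, Topology 36 (1997).
\bibitem{NW90} W. D. Neumann, J. Wahl, \emph{Casson invariant of links of singularities}, Comment. Math. Helv. 65 (1990).
\bibitem{NWa} W. D. Neumann, J. Wahl, \emph{Complete intersection singularities of splice type as universal abelian covers}, Geom. Topol. 9 (2005) 699--755.
\bibitem{NWb} W. D. Neumann, J. Wahl, \emph{Complex surface singularities with integral homology sphere links}, Geom. Topol. 9 (2005) 757--811.
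\bibitem{PP} P. Popescu-Pampu, \emph{Numerically Gorenstein surface singularities are homeomorphic to Gorenstein ones}, Duke Math. J. 159 (2011).
\bibitem{Te73} B. Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque 7--8 (1973).
\bibitem{Te} B. Teissier, Appendix to O. Zariski, \emph{Le probl\`eme des modules pour les branches planes}, Hermann (1986).
\bibitem{To} M. Tomari, \emph{The inequality $8p_g<\mu$ for hypersurface two-dimensional isolated double points}, Math. Nachr. 164 (1993).
\bibitem{Wg} P. Wagreich, \emph{Elliptic singularities of surfaces}, Amer. J. Math. 92 (1970).
\bibitem{Wa} J. Wahl, \emph{Smoothings of normal surface singularities}, Topology 20 (1981).
\end{thebibliography}
\end{document}
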